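\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Hat}{}
\renewcommand{\Hat}{H_{\rm at}}
\newcommand{\LR}{L_{\rm R}}
\newcommand{\MR}{M_{\rm R}}
\newcommand{\dom}{\operatorname{dom}}
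\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Thermal ionization of Coulomb atoms\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an atom with $N$ electrons and Coulomb interactions, coupled in the dipole approximation to the quantized electromagnetic field at positive temperature. We prove that the Liouvillean has purely absolutely continuous spectrum, for every temperature and every nonzero coupling constant. In every normal state, the probability of finding all electrons in a given bounded region tends to zero. In particular, hydrogen is completely ionized by black-body radiation. The interaction has an ultraviolet cutoff, but no cutoff in space or in the atomic energy. We split the resolvent by means of a dressed vacuum projection and prove a limiting absorption principle on its complement. A vector in the range of the projection would define an equilibrium state, and the atom has none.
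\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{General setup}

Let $N\ge1$ and $Z>0$, and consider on $\fH=L^2(\RR^{3N})$ the Hamiltonian
\begin{equation}
\Hat=-\Delta+V,\qquad V=-\sum_{j=1}^N\frac{Z}{|x_j|}+\sum_{i<j}\frac1{|x_i-x_j|}.
\end{equation}
Its partition function is infinite at all temperatures. One therefore expects that the atom cannot come to equilibrium with thermal radiation, and that it eventually loses an electron. The problem of \emph{thermal ionization} is to derive this from the dynamics of atom and field. It has been solved for weak coupling, in models where the Coulomb tail is absent or where all but finitely many bound states are decoupled from the field. We solve it for the atom itself, in the dipole approximation and with no smallness assumption.

Put $D=\sum_jx_j$ and $P=\sum_jp_j$, where $p_j=-i\nabla_{x_j}$. In polar coordinates the one-photon space is $\fh=L^2(\RR_+,d\omega;\mathfrak k)$, with $\mathfrak k=L^2(S^2\times\{1,2\})$. The Cartesian components of the polarization vectors give, after normalization, three real orthonormal vectors $e_1,e_2,e_3\in\mathfrak k$. The form factors of the electric field at the nucleus are
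\begin{equation}
g_a(\omega)=g(\omega)e_a,\qquad g(\omega)=q\,\omega^{3/2}\chi(\omega),\qquad a=1,2,3.
\end{equation}
Here $q\in\RR$ is the coupling constant and $\chi$ is a real measurable ultraviolet cutoff. Inside fields and scalar products, $g$ stands for the triple $(g_1,g_2,g_3)$. We assume that
\begin{itemize}
\item[{\bf (A1)}] $|\chi(\omega)|\le C(1+\omega)^{-4}$ for some $C$.
\item[{\bf (A2)}] (No dark frequencies.) $|\chi(\omega)|\ge c\,e^{-\lambda\omega^2}$ for some $c,\lambda>0$.
\end{itemize}
Gaussian and exponential charge distributions satisfy both conditions. Below, $C$ and $c$ denote positive constants whose values may change.

The field at inverse temperature $\beta\in(0,\infty)$ is described in the Araki--Woods representation \cite{AW,JP1}. Let $\cF$ be the symmetric Fock space over $L^2(\RR,du;\mathfrak k)$, with vacuum $\Omega$, fields $\phi(F)=2^{-1/2}(a^*(F)+a(F))$ and Weyl operators $w(F)=e^{i\phi(F)}$. Let $\fh_\beta$ consist of the $f\in\fh$ with $\|f\|_\beta^2=\int\|f(\omega)\|^2\coth(\beta\omega/2)d\omega<\infty$. With $n(\omega)=(e^{\beta\omega}-1)^{-1}$, set
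\[
\tilde f(u)=\begin{cases}\sqrt{1+n(u)}\,f(u),&u>0,\\ \sqrt{n(-u)}\ \overline{f(-u)},&u<0,\end{cases}
\qquad \Phi(f)=\phi(\tilde f),\qquad W(f)=w(\tilde f).
\]
Then $[\Phi(f),\Phi(f')]=i\Im\sca f{f'}$. The operator $\LR=d\Gamma(u)$ generates the free dynamics $W(f)\mapsto W(f_t)$, where $f_t=e^{i\omega t}f$. The $W(f)$ generate a factor $\fW$, for which $\Omega$ is cyclic and separating. Its modular operator is $e^{-\beta\LR}$ and its modular conjugation is $J_{\rm R}=\Gamma(j)$, where $(jF)(u)=\overline{F(-u)}$.

The algebra of observables is $\fM=\mathcal B(\fH)\otimes\fW$, acting on $\cK=\fH\otimes\cF$. The dynamics is $\alpha^t(A)=e^{itK}Ae^{-itK}$, where
\begin{equation}\label{K}
K=\Hat+\LR+I,\qquad I=D\cdot\Phi(g)+\kappa|D|^2,\qquad \kappa=\frac12\int_0^\infty\frac{g(\omega)^2}{\omega}d\omega.
\end{equation}
The operator $K$ is essentially self-adjoint and $\Gamma_t=e^{itK}e^{-it\LR}$ belongs to $\fM$, see Proposition \ref{dyn}. In standard form, $\fM$ acts on the first and third factors of $\cH=\fH\otimes\fH\otimes\cF$, and $J(\eta\otimes\eta'\otimes\zeta)=\overline{\eta'}\otimes\overline\eta\otimes J_{\rm R}\zeta$. The \emph{Liouvillean} $L$ is the generator of the standard implementation of $\alpha^t$ \cite{DJP},
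\begin{equation}
e^{itL}=\Gamma_t\,J\Gamma_tJ\,e^{it\LR}.
\end{equation}
Formally, $L=\Hat\otimes\one-\one\otimes\Hat+\LR+I-JIJ$. Every normal state of $\fM$ is given by a vector in $\cH$, and every stationary normal state by a vector in $\ker L$. An example of a normal state is the product of any atomic state with the thermal state of the field. Let $\Pi_R$ be multiplication by the indicator function of $\{\max_j|x_j|\le R\}$.

\begin{thm}[Thermal ionization]\label{main}
Assume {\rm(A1)} and {\rm(A2)}. For all $N\ge1$, $Z>0$, $\beta\in(0,\infty)$ and $q\neq0$ the following holds.

{\bf (1)} The spectrum of $L$ is purely absolutely continuous. In particular, there is no stationary normal state.

{\bf (2)} For every normal state $\rho$ of $\fM$ and every $R<\infty$,
\begin{equation}\label{ion}
\lim_{t\to\pm\infty}\rho\big(\alpha^t(\Pi_R)\big)=0.
\end{equation}
\end{thm}

\noindent{\bf Remarks and discussion.}
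\smallskip

1. Conjugation by the unitary $\exp(iD\cdot\Phi(ig/\omega))\in\fM$ turns \eqref{K} into the minimally coupled expression $\sum_j(p_j+\Phi(ig/\omega))^2+V+\LR$ and leaves $\Pi_R$ unchanged. The theorem thus concerns non-relativistic QED in the dipole approximation, in either of the two usual gauges.

2. The electrons have been taken spinless and distinguishable. Including spin replaces $L$ by $L\otimes\one$, and imposing the Pauli principle restricts this operator to a reducing subspace. So the theorem holds for physical electrons as well.

3. No Fermi golden rule condition on atomic matrix elements is assumed. For hydrogen, one would have to control infinitely many of them, with rates that tend to zero along the Rydberg series.

4. The limit \eqref{ion} involves no time average. For $N=1$ it means complete ionization. For $N\ge2$ it says that at least one electron leaves, and we do not prove that all of them do. We obtain no rate of convergence. Sharp ultraviolet cutoffs and retardation effects beyond the dipole approximation are not covered.

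\subsection{History and related work}

The spectral theory of thermal Liouvilleans was developed for return to equilibrium of small systems \cite{JP1,BFS}. Thermal ionization was first proved by Fr\"ohlich and Merkli \cite{FM}, for an idealized atom. Fr\"ohlich, Merkli and Sigal \cite{FMS} treated Schr\"odinger operators, with an interaction regularized so that only finitely many bound states are coupled to the field. Hasler and Siebert \cite{HS} dispensed with this regularization for smooth, compactly supported potentials and a coupling with a spatial cutoff. These three papers use positive commutators and require small coupling. They exclude stationary normal states, which gives information on time averages. To our knowledge the problem has been open for the hydrogen atom with all its levels coupled, even at weak coupling, and absolute continuity has not been shown in any of these models. Their interactions are cut-off versions of ours, so Theorem \ref{main} does not formally contain their results. Among the results for strong coupling at positive temperature we mention \cite{Mo} and \cite{KMS}, which concern systems with finitely many levels.

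Our argument formally resembles that of K\"onenberg and Merkli \cite{KM}. They decompose the resolvent of the Liouvillean by the Feshbach map, control the part orthogonal to the reservoir vacuum by a limiting absorption principle valid at all energies, and decide the fate of the remaining block by the Fermi golden rule. No complex deformation is needed. In \cite{KM} the remaining block is a finite matrix and there is a small parameter. We have neither. We project not onto the bare vacuum but onto the vacuum of the incoming and outgoing fields. The counterpart of the golden rule is an exact detailed balance relation.

Several ideas are borrowed. Asymptotic fields go back to \cite{HK}. That incoming and outgoing radiation together determine the motion of a particle is the basis of the work of Jak\v si\'c and Pillet on classical dissipative systems \cite{JP2}. Condition (A2) is a quantitative form of the Wiener condition of \cite{KS}. The derivation of the KMS condition from stability or detailed balance originates in \cite{HKT,KFGV}. The last step in Section \ref{gensect} is a version of the irreducibility of the algebra of densities and currents \cite{Go}.

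\subsection{Outline of the proof of Theorem \ref{main}}

For an element $B\in\fM$ which is entire for $\alpha^t$, define the bounded operator
\begin{equation}\label{defect}
\delta(B)=\alpha^{i\beta/2}(B)-JB^*J
\end{equation}
on $\cH$. It measures the failure of detailed balance. If $q=0$ and $B\in\fW$, then Tomita's relation $J_{\rm R}B^*\Omega=e^{-\beta\LR/2}B\Omega$ says that $\delta(B)$ vanishes on the vacuum sector $\fH\otimes\fH\otimes\Omega$. For $q\ne0$ we let $B$ run through time-smeared Weyl operators of the incoming and outgoing fields, and we let $Q$ be the orthogonal projection onto the joint kernel of the $\delta(B)$. This projection commutes with $L$. The self-energy in the Feshbach map therefore vanishes, and
\begin{equation}\label{split}
(L-z)^{-1}=(QLQ-z)^{-1}\oplus(Q^\perp LQ^\perp-z)^{-1}.
\end{equation}

Radiation that will reach the atom in the distant future is still free and thermal at time zero. This yields a limiting absorption principle for the second summand in \eqref{split}, in one half plane at a time. By the F.~and M.~Riesz theorem, one half plane suffices for absolute continuity (Proposition \ref{lap}).

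It remains to show that $Q=0$. A unit vector in $\Ran Q$ satisfies the KMS condition on the algebra $\fR$ generated by the asymptotic fields. The outgoing field differs from the incoming one by the acceleration of the dipole. From the acceleration we recover the force exerted by the nucleus, and from this force all permutation invariant observables (Proposition \ref{gen}). So the vector defines a normal equilibrium state. There is no such state, because the Gibbs distribution of the coupled system has infinite mass. This infinite distribution exists as a weight, and it also allows us to deduce part (2) of the theorem from part (1). We begin with it.

\section{Application to the dynamics of the atom}

\subsection{The Gibbs weight}

Let $\fS\subset\mathcal B(\fH)$ be the algebra spanned by the permutations $U_\pi$ of the electrons, and let $\fM_{\rm s}=\fS'\otimes\fW$ be the algebra of permutation invariant observables. We identify $A\in\mathcal B(\fH)$ with $A\otimes\one\in\fM$.

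\begin{thm}\label{weight}
There is a faithful normal semifinite weight $\varphi$ on $\fM$ with modular group $\sigma^\varphi_t=\alpha^{-\beta t}$, such that

{\bf (1)} $\varphi(\Pi_R)<\infty$ for all $R<\infty$,

{\bf (2)} $\varphi(e)=\infty$ for every nonzero projection $e\in\fS$.
\end{thm}

The proof is in Appendix \ref{appweight} and does not use Theorem \ref{main}.

\begin{cor}[Absence of equilibrium]\label{nokms}
$\fM_{\rm s}$ has no normal $(\alpha^t,\beta)$-KMS state.
\end{cor}

\begin{proof}
The algebra $\fM_{\rm s}$ is a finite direct sum of factors. Each of them is mapped isomorphically onto $e\fM e$ by $A\mapsto Ae$, for a suitable minimal projection $e\in\fS$. As $e$ commutes with $K$, this map intertwines the dynamics. A normal KMS state on $\fM_{\rm s}$ thus gives one on some factor $e\fM e$. There it is faithful, since its support is central, and its modular group is $\alpha^{-\beta t}$. The projection $e$ lies in the centralizer of $\varphi$, so the restriction of $\varphi$ to $e\fM e$ is semifinite and has the same modular group. Two faithful normal semifinite weights on a factor with the same modular group are proportional \cite[Chapter VIII]{Ta}. Hence $\varphi(e)<\infty$, contrary to Theorem \ref{weight}(2).
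\end{proof}

\subsection{Escape of the electrons}

\begin{proof}[Proof of Theorem \ref{main}(2), given part (1)]
Let $\mathfrak n=\{A\in\fM:\varphi(A^*A)<\infty\}$. By uniqueness of the standard form, we may view the GNS map of $\varphi$ as a map $\Lambda:\mathfrak n\to\cH$ with dense range, with modular conjugation $J$ and modular operator $e^{-\beta L}$. For $A,B\in\mathfrak n$ one has \cite[Chapters VII--IX]{Ta}
\[
\Lambda(\alpha^t(A))=e^{itL}\Lambda(A),\qquad AJ\Lambda(B)=JBJ\Lambda(A).
\]
Since $\Pi_R\in\mathfrak n$ by Theorem \ref{weight}(1), it follows that
\[
\alpha^t(\Pi_R)J\Lambda(B)=JBJ\,e^{itL}\Lambda(\Pi_R).
\]
By part (1) and the Riemann--Lebesgue lemma, the right side tends weakly to zero as $t\to\pm\infty$. The vectors $J\Lambda(B)$ are dense and $\|\alpha^t(\Pi_R)\|=1$. So $\alpha^t(\Pi_R)\to0$ weakly on $\cH$, which is \eqref{ion}.
\end{proof}

\begin{cor}[Decay of all bound states]
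If $\rho$ is a normal state and $A$ is a compact operator on $\fH$, then $\rho(\alpha^t(A))\to0$. In particular, the population of each eigenstate of $\Hat$, including the ground state, tends to zero.
\end{cor}

\begin{proof}
We have $\|A-A\Pi_R\|\to0$ as $R\to\infty$, and $|\rho(\alpha^t(A\Pi_R))|^2\le\|A\|^2\rho(\alpha^t(\Pi_R))$.
\end{proof}

\section{Proof of Theorem \ref{main}(1)}

\subsection{Incoming and outgoing fields}

Let $\MR=d\Gamma(1+|u|)$ and $M=\Hat+|x|^2+\MR+C_0$, with $C_0$ so large that $M\ge1$. Let $\cQ=\dom M^{1/2}$, with norm $\|M^{1/2}\cdot\|$. The operators $D$, $P$ and $\Phi(f)$ are bounded from $\cQ$ to $\cK$, the last one with norm at most $C\|f\|_\beta$. We write $D(t)=e^{itK}De^{-itK}$ and $P(t)=e^{itK}Pe^{-itK}$. For $f\in\fh_\beta$ define the $\RR^3$-valued functions
\begin{equation}\label{hk}
h_f(t)=\Im\sca{f_{-t}}{g},\qquad k_f(t)=-\Im\sca{f_{-t}}{\omega^{-2}g}.
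\end{equation}
By (A1), $\int g^2(\omega^{-4}+1)\tanh(\beta\omega/2)d\omega<\infty$. So the integrals in \eqref{hk} converge, $k_f''=h_f$, and
\begin{equation}\label{kcont}
|k_f(0)|+|k_f'(0)|\le C\|f\|_\beta.
\end{equation}

\begin{prop}\label{dyn}
{\bf (1)} $K$ is essentially self-adjoint on $\dom M$, and $\Gamma_t\in\fM$. The group $e^{itK}$ restricts to a strongly continuous group on $\cQ$, of norm at most $e^{c|t|}$.

{\bf (2)} Let $\psi\in\cQ$ and $(1+\omega)f\in\fh_\beta$. Then $\frac d{dt}D(t)\psi=2P(t)\psi$, and
\begin{equation}\label{duhamel}
\alpha^t(W(f_{-t}))\psi=W(f)\psi+i\int_0^t\alpha^s(W(f_{-s}))\,h_f(s)\cdot D(s)\psi\,ds.
\end{equation}
\end{prop}

The proof is in Appendix \ref{appdyn}. Since $D(s)\psi$ is only known to be $O(e^{c|s|})$, we need test functions for which $h_f$ decays very fast. With $\lambda$ as in (A2), put
\[
f^a(\omega)=i\omega^2e^{-2\lambda\omega^2}g(\omega)^{-1}e_a,\qquad a=1,2,3.
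\]
Then $\|f^a(\omega)\|\le C\omega^{1/2}e^{-\lambda\omega^2}$, so $(1+\omega)f^a\in\fh_\beta$. For $f=f^a_s$ only the $a$-th component of $k_f(t)$ is nonzero, and it equals
\begin{equation}\label{gauss}
\int_0^\infty\cos(\omega(t-s))e^{-2\lambda\omega^2}d\omega=\sqrt{\frac\pi{8\lambda}}\;e^{-(t-s)^2/8\lambda}.
\end{equation}
Let $\cT$ be the real span of the $f_s^a$, $s\in\RR$, and of the continuous, compactly supported functions on $(0,\infty)$ with values orthogonal to $e_1,e_2,e_3$. For the latter, $k_f=0$.

The space $\cT$ is invariant under $f\mapsto f_t$, and it is dense in $\fh_\beta$. Indeed, suppose that $f'$ is orthogonal to $\cT$ for the real scalar product of $\fh_\beta$. Then $f'$ takes values in the span of the $e_a$. Moreover $v_a(\omega)=\sca{f'(\omega)}{f^a(\omega)}\coth(\beta\omega/2)$ is integrable and $\Re\int_0^\infty e^{i\omega s}v_a\,d\omega=0$ for all $s\in\RR$. So $v_a=0$, and $f'=0$.

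\begin{lem}\label{asym}
For $f\in\cT$, the strong limits $W_\pm(f)=\lim_{t\to\pm\infty}\alpha^t(W(f_{-t}))$ exist. They are unitary elements of $\fM_{\rm s}$, with $W_\pm(f)^*=W_\pm(-f)$ and $\alpha^t(W_\pm(f))=W_\pm(f_t)$. For $\psi\in\cQ$,
\begin{gather}
\|(W_\pm(f_t)-W(f_t))\psi\|\le C(f,\psi)\min\{1,e^{\pm t}\},\label{far}\\
-i\tfrac d{ds}W_\pm(sf)\psi\big|_{s=0}=\Phi_\pm(f)\psi:=\Phi(f)\psi+\int_0^{\pm\infty}h_f(t)\cdot D(t)\psi\,dt.\label{phipm}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{gauss}, $h_f$ has Gaussian decay. So the integral in \eqref{duhamel} converges absolutely as $t\to\pm\infty$. The limits exist on $\cQ$, hence on $\cK$, and so do the limits of the adjoints (replace $f$ by $-f$). The algebraic properties follow from the definition and the fact that $K$ and $W(f)$ commute with $\fS$. Since $h_{f_t}(s)=h_f(s-t)$, the left side of \eqref{far} is at most $C\int_0^\infty|h_f(\pm s-t)|e^{cs}ds$. It is also at most $2\|\psi\|$. This gives \eqref{far}. Finally, write \eqref{duhamel} for $sf$ and $t=\pm\infty$, subtract $\psi$, divide by $s$, and use dominated convergence to get \eqref{phipm}.
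\end{proof}

We denote by $\fR\subset\fM_{\rm s}$ the von Neumann algebra generated by all $W_+(f)$ and $W_-(f)$, $f\in\cT$. It is invariant under $\alpha^t$.

\subsection{Estimates on the complement of the dressed vacuum}

Let $\fG_\pm$ be the set of operators
\begin{equation}\label{smear}
B=\int_\RR\gamma(s)W_\pm(f_s)\,ds,\qquad \gamma(s)=e^{-m(s-z)^2},\quad f\in\cT,\ m>0,\ z\in\CC.
\end{equation}
They are entire for $\alpha^t$, and $\alpha^\zeta(B)$ is obtained by replacing $\gamma$ with $\gamma(\cdot-\zeta)$. The sets $\fG_\pm$ are invariant under $\alpha^\zeta$, $\zeta\in\CC$, and under adjoints. Let $Q$ be the orthogonal projection in $\cH$ onto
\[
\bigcap_{B\in\fG_+\cup\fG_-}\ker\delta(B).
\]
Since $e^{itL}$ commutes with $J$, we have $e^{itL}\delta(B)e^{-itL}=\delta(\alpha^t(B))$. So $Q$ commutes with $L$. The ranges of the operators $\delta(B)^*$ span a dense subspace of $\Ran Q^\perp$.

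\begin{prop}[Limiting absorption principle]\label{lap}
Let $\Psi=\eta\otimes\eta'\otimes w(F)\Omega$, where $\eta,\eta'\in C_c^\infty(\RR^{3N})$ and $F\in C_c^\infty(\RR;\mathfrak k)$. For $B\in\fG_\pm$,
\begin{equation}\label{lapeq}
\sup_{\epsilon>0}\int_\RR\big\|\delta(B)(L-E\pm i\epsilon)^{-1}\Psi\big\|^2dE<\infty.
\end{equation}
The singular spectral subspace of $L$ is contained in $\Ran Q$.
\end{prop}

\begin{proof}
We treat $B\in\fG_-$. For $\fG_+$, reverse the sign of $t$. By Plancherel's theorem, \eqref{lapeq} is equivalent to
\begin{equation}\label{smooth}
\int_0^\infty\|\delta(B)e^{-itL}\Psi\|^2dt<\infty.
\end{equation}
Put $\gamma_1(s)=\gamma(s-i\beta/2)$ and $\bar\gamma=|\gamma|+|\gamma_1|$. Then
\[
e^{itL}\delta(B)e^{-itL}=\int_\RR\big\{\gamma_1(s)W_-(f_{t+s})-\gamma(s)JW_-(-f_{t+s})J\big\}ds.
\]
Let $\delta^0_t$ be the same expression with $W$ in place of $W_-$. The vector $J\Psi$ has the same form as $\Psi$, and $\eta\otimes w(F)\Omega\in\cQ$. So \eqref{far} applies to both terms and gives
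\begin{equation}\label{est1}
\|(e^{itL}\delta(B)e^{-itL}-\delta_t^0)\Psi\|\le C\int_\RR\bar\gamma(s)e^{-t-s}ds\le Ce^{-t}.
\end{equation}

The operator $\delta_t^0$ acts on $\cF$ only, and $\delta^0_t\Omega=0$ by Tomita's relation for $\fW$. It is a superposition of the Weyl operators $w(e^{iu(t+s)}\tilde f)$ and $w(e^{iu(t+s)}j\tilde f)$. Conjugation by $w(F)$ multiplies $w(G)$ by a phase that differs from $1$ by at most $|\sca FG|$. Hence
\begin{equation}\label{est2}
\|\delta_t^0w(F)\Omega\|\le\int_\RR\bar\gamma(s)\vartheta(t+s)ds,\qquad
\vartheta(t)=|\sca F{e^{iut}\tilde f}|+|\sca F{e^{iut}j\tilde f}|.
\end{equation}
As $F$ is bounded, $\vartheta\in L^2(\RR)$ by Plancherel's theorem. Now \eqref{smooth} follows from \eqref{est1}, \eqref{est2} and Young's inequality.

For the last assertion, fix $\Psi'\in\cH$ and consider the finite complex measure $\mu(S)=\sca{\delta(B)^*\Psi'}{\one_S(L)\Psi}$. By \eqref{smooth}, $\hat\mu(t)=\int e^{-itE}d\mu(E)$ is square integrable on $(0,\infty)$. Choose $v\in L^2(\RR)$ with $\hat v=\hat\mu$ on $(0,\infty)$. The Fourier transform of $(E-i)^{-1}$ is supported in $(-\infty,0]$. So $(E-i)^{-1}(d\mu-v\,dE)$ is a finite measure whose Fourier transform vanishes on $(0,\infty)$. By the F.~and M.~Riesz theorem \cite{Ko}, such a measure is absolutely continuous, and then so is $\mu$.

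If $P_{\rm sing}$ is the projection onto the singular subspace of $L$, the singular part of $\mu$ has total mass $\sca{\Psi'}{\delta(B)P_{\rm sing}\Psi}$. This number is therefore zero. The vectors $\Psi$ form a total set, so $\delta(B)P_{\rm sing}=0$.
\end{proof}

\subsection{The algebra generated by the radiation}\label{gensect}

\begin{prop}\label{gen}
$\fR=\fM_{\rm s}$.
\end{prop}

\begin{proof}
We work on $\cK$. Let $X\in\mathcal B(\cK)$ belong to the commutant $\fR'$. We must show that $X\in\fM_{\rm s}'=\fS\otimes\fW'$. For a symmetric operator $A$, let $[X,A]$ denote the form
\[
(\psi',\psi)\mapsto\sca{X^*\psi'}{A\psi}-\sca{A\psi'}{X\psi}.
\]
We use two elementary facts.
\begin{itemize}
\item[(i)] Let $U(s)\in\fR$ be unitary with $U(0)=\one$. If, on some subspace, the strong derivatives of $U(s)$ and $U(s)^*$ at $s=0$ are $iA$ and $-iA$, then $[X,A]=0$ on this subspace.
\item[(ii)] If $[X,A]=0$ on a core of a self-adjoint operator $A$, then $X$ commutes with all bounded functions of $A$.
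\end{itemize}
Let $\Sigma\subset\RR^{3N}$ be the set of configurations in which the points $0,x_1,\dots,x_N$ are distinct. It is open, connected and of full measure. Put $\cD=C_c^\infty(\Sigma)\otimes\dom\MR^2$ (algebraic tensor product). This space is a core for every $\Phi(f)$ and for multiplication by every real function in $C^\infty(\Sigma)$.

\smallskip
{\it Step 1: the acceleration.} By (i) and \eqref{phipm}, $[X,\Phi_\pm(f)]=0$ on $\cQ$ for $f\in\cT$. Fix $\psi,\psi'\in\cQ$ and let $Y(t)\in\CC^3$ be the value of $[X,D(t)]$ on this pair. Then $|Y(t)|\le Ce^{c|t|}$. Subtracting the relations for $\Phi_+$ and $\Phi_-$ gives
\[
\int_\RR k_f''(t)\cdot Y(t)\,dt=0,\qquad f\in\cT.
\]
By \eqref{gauss}, the convolution of $Y$ with a Gaussian $G$ has vanishing second derivative. So $G*(Y-\ell)=0$ for some affine function $\ell$. This says that the two-sided Laplace transform of $G\,(Y-\ell)$ vanishes, whence $Y=\ell$. Since $Y'(t)$ is the value of $2[X,P(t)]$, we obtain
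\begin{equation}\label{const}
[X,P(t)]=[X,P]\quad\text{on }\cQ,\text{ for all }t.
\end{equation}

\smallskip
{\it Step 2: the electric field.} Insert the affine function $Y$ in $[X,\Phi_-(f)]=0$ and integrate by parts twice. The result is
\begin{equation}\label{fields}
[X,\Phi(f)]=k_f'(0)\cdot[X,D]-2k_f(0)\cdot[X,P]\quad\text{on }\cQ.
\end{equation}
By \eqref{kcont} and the density of $\cT$, this extends to all $f\in\fh_\beta$. For $f=g_a$ we have $k_f(0)=0$, and $k_f'(0)$ is $-2\kappa$ times the $a$-th unit vector. Therefore
\begin{equation}\label{efield}
[X,\Phi(g)+2\kappa D]=0\quad\text{on }\cQ.
\end{equation}

\smallskip
{\it Step 3: the force of the nucleus.} If $\psi\in\cD$, then $\psi,K\psi\in\cQ$ and $P\psi\in\dom K$. So $e^{-itK}\psi$ is differentiable in $\cQ$, and
\[
\tfrac d{dt}P(t)\psi\big|_{t=0}=i[K,P]\psi=-Z\sum_j\frac{x_j}{|x_j|^3}\,\psi-N\big(\Phi(g)+2\kappa D\big)\psi.
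\]
The forces between electrons have cancelled. Let $\cU$ be the real vector space of real functions $v\in C^\infty(\Sigma)$ such that $e^{isv}\in\fR$ for all $s\in\RR$. As $X\in\fR'$ is arbitrary, \eqref{const}, \eqref{efield} and (ii) show that the three components of $\sum_jx_j|x_j|^{-3}$ belong to $\cU$.

\smallskip
{\it Step 4: symmetric functions.} Let $v\in\cU$ and $r\in\RR$. The unitaries $U(s)=e^{-irv}\alpha^s(e^{irv})$ lie in $\fR$. Since $e^{irv}$ preserves $\cD\subset\dom K$, fact (i) applies on $\cD$ with
\[
A=e^{-irv}Ke^{irv}-K=r\,A_v+r^2|\nabla v|^2,\qquad A_v=\nabla v\cdot p+p\cdot\nabla v,
\]
where $p=-i\nabla$ on $\RR^{3N}$. Both coefficients of this polynomial in $r$ give vanishing commutators,
\begin{equation}\label{current}
[X,A_v]=0,\qquad[X,|\nabla v|^2]=0\qquad\text{on }\cD.
\end{equation}
By (ii) and polarization, $\cU$ is closed under $(v,v')\mapsto\nabla v\cdot\nabla v'$.

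On functions of the form $\sum_jb(x_j)$, this operation acts by $(b,b')\mapsto\nabla b\cdot\nabla b'$. On $\RR^3\setminus\{0\}$ we have $\sum_a|\nabla(y_a|y|^{-3})|^2=6|y|^{-6}$. Also, $\nabla|y|^{-6}\cdot\nabla b=6k|y|^{-8}b$ if $b$ is homogeneous of degree $-k$. Starting from Step 3, we find that $\cU$ contains
\begin{equation}\label{powers}
\sum_j|x_j|^{-6-8l}\quad\text{and the components of}\quad\sum_jx_j|x_j|^{-3-8l},\qquad l=0,1,2,\dots
\end{equation}
The first family consists of the moments of a finitely supported measure with atoms at the points $|x_j|^{-8}$. So it determines the radii $|x_j|$ up to order. If the radii are distinct, the second family determines the corresponding $x_j$, by inversion of a Vandermonde matrix. Thus the countably many Borel functions \eqref{powers} separate the points of
\[
\Sigma_0=\{0<|x_1|<\dots<|x_N|\},
\]
and so they generate its Borel $\sigma$-algebra. Up to a null set, $\Sigma_0$ is a fundamental domain for the permutations. It follows that $\fR$ contains all bounded symmetric functions of $x$, and that $\cU$ contains all real symmetric functions in $C^\infty(\Sigma)$.

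\smallskip
{\it Step 5: conclusion.} In particular, the components of $D$ belong to $\cU$, and $A_{D_a}=2P_a$. So $[X,D]=[X,P]=0$ on $\cD$. By \eqref{fields} and (ii), $X$ commutes with every $W(f)$. Hence $X\in\mathcal B(\fH)\otimes\fW'$.

For $\zeta,\zeta'\in\dom\MR^2$, define $X_0\in\mathcal B(\fH)$ by $\sca{\eta'}{X_0\eta}=\sca{\eta'\otimes\zeta'}{X(\eta\otimes\zeta)}$. It commutes with the bounded symmetric functions. Identifying $\fH$ with $L^2(\Sigma_0)\otimes\CC^{N!}$, we see that $X_0=\sum_\pi m_\pi U_\pi$ with $m_\pi\in L^\infty(\RR^{3N})$.

Let $O$ be a ball with closure in $\Sigma$, so small that the permuted copies of its closure are disjoint. Choose a symmetric $v\in C^\infty(\Sigma)$ which agrees on $O$ with one of the $3N$ coordinates. The operator $A_v$ commutes with the $U_\pi$. Evaluate $[X_0,A_v]=0$ on test functions $\eta',\eta$ such that $\eta'$ and $U_\pi\eta$ are supported in $O$. Only the term $m_\pi U_\pi$ contributes, and we find that the corresponding partial derivative of $m_\pi$ vanishes on $O$, as a distribution. Since $\Sigma$ is connected, each $m_\pi$ is constant. So $X_0\in\fS$ for all $\zeta,\zeta'$, and $X\in\fS\otimes\fW'$.
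\end{proof}

\subsection{Completion of the proof}

By Proposition \ref{lap} it suffices to show that $Q=0$. Suppose that $\Psi\in\Ran Q$ is a unit vector, and let $\rho=\sca\Psi{\cdot\,\Psi}$.

Let $\mathfrak A$ be the algebra generated by $\fG_+\cup\fG_-$. It is a $*$-algebra of entire elements and is invariant under $\alpha^\zeta$, $\zeta\in\CC$. Letting $m\to\infty$ in \eqref{smear}, with $z=0$ and after normalization, shows that $\mathfrak A$ is $\sigma$-weakly dense in $\fR$. If $\delta(B_1)\Psi=\delta(B_2)\Psi=0$, then
\[
\alpha^{i\beta/2}(B_1B_2)\Psi=\alpha^{i\beta/2}(B_1)JB_2^*J\Psi=JB_2^*J\,\alpha^{i\beta/2}(B_1)\Psi=J(B_1B_2)^*J\Psi,
\]
because $J\fM J=\fM'$. So $\delta(B)\Psi=0$ for all $B\in\mathfrak A$. Using this for $B$ and for $B^*$, we get for $A,B\in\mathfrak A$
\[
\rho\big(A\,\alpha^{i\beta/2}(B)\big)=\sca{JBJ\Psi}{A\Psi}=\sca{\alpha^{i\beta/2}(B^*)\Psi}{A\Psi}=\rho\big(\alpha^{-i\beta/2}(B)A\big).
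\]
Replacing $B$ by $\alpha^{i\beta/2}(B)$ gives $\rho(A\alpha^{i\beta}(B))=\rho(BA)$. This is the KMS condition \cite[Definition 5.3.1]{BR}. So $\rho$ is a normal KMS state on $\fR$. By Proposition \ref{gen}, $\fR=\fM_{\rm s}$, and we have a contradiction to Corollary \ref{nokms}. \qed

\appendix

\section{Proof of Proposition \ref{dyn}}\label{appdyn}

We use the commutator theorem in the following form \cite{FL,Fr}. Let $M\ge1$ be self-adjoint, and let $K$ be symmetric on a core of $M$ on which
\begin{equation}\label{comm}
\|K\psi\|\le C\|M\psi\|,\qquad|\sca{K\psi}{M\psi}-\sca{M\psi}{K\psi}|\le C\sca\psi{M\psi}.
\end{equation}
Then $K$ is essentially self-adjoint on every core of $M$, and $\|M^{1/2}e^{itK}\psi\|\le e^{c|t|}\|M^{1/2}\psi\|$ for $\psi\in\dom M^{1/2}$.

The potential $V$ is infinitesimally bounded relative to $-\Delta+|x|^2$. So $\Hat$, $|x|^2$ and $\MR$ are $M$-bounded, and $C_c^\infty(\RR^{3N})\otimes\dom\MR^2$ is a core for $M$. The first bound in \eqref{comm} follows. Since $V$ commutes with $I$ and $|x|^2$, we have
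\[
[K,M]=[-\Delta,|x|^2]+\kappa[|D|^2,-\Delta]+[D,-\Delta]\cdot\Phi(g)+D\cdot[\Phi(g),\MR].
\]
By (A1), $(1+|u|)\tilde g_a\in L^2$. Each term is therefore a sum of products of two operators that are bounded from $\cQ$ to $\cK$. This gives the second bound in \eqref{comm}. The restricted group on $\cQ$ is locally bounded and weakly continuous, hence strongly continuous.

The operator $I$ is a direct integral over $x$ of shifted field operators, so $e^{itI}\in\fM$. By the Trotter formula,
\[
\Gamma_t=\lim_{m\to\infty}\big(e^{it(\Hat+\LR)/m}e^{itI/m}\big)^me^{-it\LR}\in\fM.
\]
This proves (1).

By interpolation, $K$ is bounded from $\cQ$ to its dual $\cQ^*$. So for $\psi\in\cQ$, the vector $\psi_t=e^{-itK}\psi$ is continuous in $\cQ$ and $C^1$ in $\cQ^*$. Let $A(t)$ be either $W(f_{-t})$ or the constant family $e^{ik\cdot D}$, $k\in\RR^3$. These operators and their adjoints are strongly continuous on $\cQ$, and $A(t)\psi$ is $C^1$ in $\cK$. The product rule gives, for $\psi,\psi'\in\cQ$,
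\[
\tfrac d{dt}\sca{\psi'_t}{A(t)\psi_t}=\sca{\psi_t'}{(i[K,A(t)]+\dot A(t))\psi_t},
\]
with the commutator taken as a form on $\cQ$.

For $A(t)=W(f_{-t})$ we have $i[\LR,A(t)]+\dot A(t)=0$. The relation
\begin{equation}\label{shift}
W(f)^*\Phi(g)W(f)=\Phi(g)+\Im\sca fg
\end{equation}
shows that $[I,A(t)]=A(t)\,h_f(t)\cdot D$. This proves \eqref{duhamel}. For $A=e^{ik\cdot D}$ we have $[K,A]=A(2k\cdot P+N|k|^2)$. Integrating in $t$ and differentiating at $k=0$ gives $D(t)\psi=D\psi+2\int_0^tP(s)\psi\,ds$. \qed

\section{Proof of Theorem \ref{weight}}\label{appweight}

\subsection{Construction of the weight}

We use the following theorem of Connes on spatial derivatives (\cite{Co}, see also \cite[Section IX.3]{Ta}). Let $\fM$ act on $\cK$, and let $\nu$ be a faithful normal state on $\fM'$ with GNS vector $\Omega_\nu$. Let $T$ be an injective positive self-adjoint operator such that $T^{it}YT^{-it}=\sigma^\nu_{-t}(Y)$ for $Y\in\fM'$. Then $T=d\varphi/d\nu$ for a unique faithful normal semifinite weight $\varphi$ on $\fM$. Its modular group is implemented by $T^{it}$, and
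\[
\varphi(R_\xi R_\xi^*)=\|T^{1/2}\xi\|^2\in[0,\infty]
\]
for every $\xi\in\cK$ such that $R_\xi:Y\Omega_\nu\mapsto Y\xi$ is bounded.

In our case $\fM'=\one\otimes\fW'$. We take for $\nu$ the vacuum state, whose modular group on $\fW'$ is implemented by $e^{i\beta t\LR}$, and we take $T=e^{-\beta K}$. The hypothesis on $T$ holds because $\Gamma_t\in\fM$. For $\xi=\eta\otimes W(f)\Omega$ we have $R_\xi\zeta=\eta\otimes W(f)\zeta$, so $R_\xi R_\xi^*=|\eta\rangle\langle\eta|\otimes\one$. Thus $\sigma_t^\varphi=\alpha^{-\beta t}$, and
\begin{equation}\label{rankone}
\varphi(|\eta\rangle\langle\eta|)=\big\|e^{-\beta K/2}\big(\eta\otimes W(f)\Omega\big)\big\|^2\qquad\text{for all }\eta\in\fH,\ f\in\fh_\beta.
\end{equation}

\subsection{The total mass is infinite}

Let $e\in\fS$ be a nonzero projection, and choose a unit vector $\eta\in C_c^\infty(\RR^{3N})\cap\Ran e$. For $y\in\RR^3$, let $\eta_y\in\Ran e$ be obtained by translating all electrons by $y$. We move the field along with them, putting
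\[
f=iN\,y\cdot g/\omega,\qquad \xi_y=\eta_y\otimes W(f)\Omega\in\dom M.
\]
In the vector $W(f)\Omega$, the expectation of $\Phi(g)$ is $-2\kappa Ny$ by \eqref{shift}, and that of $\LR$ is $\frac12\sca f{\omega f}=\kappa N^2|y|^2$. These contributions cancel the $y$-dependence of the expectation of $\kappa|D|^2$. Hence
\[
\sca{\xi_y}{K\xi_y}=\sca{\eta_y}{\Hat\eta_y}+\kappa\sca\eta{|D|^2\eta}\le C,
\]
uniformly in $y$. By \eqref{rankone} and Jensen's inequality, $\varphi(|\eta_y\rangle\langle\eta_y|)\ge e^{-\beta C}$. There are infinitely many $\eta_y$ with mutually disjoint supports, so $\varphi(e)=\infty$. This proves (2).

\subsection{The local mass is finite}

We first show that
\begin{equation}\label{dom}
\|e^{-\beta K/2}(\eta\otimes\Omega)\|^2\le\sca\eta{e^{-\beta\Hat}\eta}\qquad\text{for }0\le\eta\in\fH.
\end{equation}
The mechanism is the positivity of the Euclidean action induced by a translation invariant coupling \cite{CL}.

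Let $D^{(m)}=\theta(D/m)D$, where $\theta\in C_c^\infty(\RR^3)$ takes values in $[0,1]$ and equals one near the origin. Let $K_m$ be \eqref{K} with $D^{(m)}$ in place of $D$. It satisfies \eqref{comm}, and $K_m\psi\to K\psi$ for $\psi\in\dom M$. So $K_m\to K$ in the strong resolvent sense, and $\|e^{-\beta K/2}\xi\|\le\liminf_m\|e^{-\beta K_m/2}\xi\|$ for all $\xi$. It suffices to prove \eqref{dom} for $K_m$.

Put $H=\Hat+\kappa|D^{(m)}|^2$, $\xi=\eta\otimes\Omega$, and
\[
\mathcal C(z)=\frac12\int_0^\infty g(\omega)^2\big\{(1+n(\omega))e^{-z\omega}+n(\omega)e^{z\omega}\big\}d\omega.
\]
For imaginary $z$, the Dyson series and Wick's theorem give
\begin{multline*}
\sca\xi{e^{-zK_m}\xi}=\sum_{k\ge0}z^{2k}\int_{0\le s_1\le\dots\le s_{2k}\le1}ds\ \sum_{a_1,\dots,a_{2k}}\ \sum_{\rm pairings}\ \prod_{\{i<j\}}\delta_{a_ia_j}\,\mathcal C(z(s_j-s_i))\\
\times\big\langle\eta,e^{-z(1-s_{2k})H}D^{(m)}_{a_{2k}}\cdots e^{-z(s_2-s_1)H}D^{(m)}_{a_1}e^{-zs_1H}\eta\big\rangle.
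\end{multline*}
On the strip $0\le\Re z\le\beta$ we have $|\mathcal C(z)|\le\mathcal C(0)$, and $H$ is bounded below. So the $k$-th term is at most $C(C|z|^2)^k/k!$. The series defines a function that is continuous on the strip and analytic in its interior.

Let $\mu$ be the spectral measure of $K_m$ in $\xi$. The function $\int_{[0,\infty)}e^{-zE}d\mu(E)$ is analytic for $\Re z>0$. By Morera's theorem, the function $\int_{(-\infty,0)}e^{-zE}d\mu(E)$, defined for $\Re z\le0$, therefore continues analytically to $\Re z<\beta$. The Laplace transform of a positive measure is singular at its abscissa of convergence, so this integral converges for $\Re z<\beta$. By monotone convergence, $\|e^{-\beta K_m/2}\xi\|^2$ equals the value of the series at $z=\beta$.

At $z=\beta$ we apply the Feynman--Kac formula for $H$ and sum the series. Let $X_s$ be the Brownian motion generated by $\Delta$, and write $d_s=D^{(m)}(X_s)$. The result is
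\[
\int dx\ \mathbb E_x\Big[\eta(X_0)\eta(X_\beta)\,e^{-\int_0^\beta V(X_s)ds}\,e^{-S}\Big],
\]
where
\[
S=\kappa\int_0^\beta|d_s|^2ds-\frac12\int_0^\beta\!\!\int_0^\beta\mathcal C(|s-s'|)\,d_s\cdot d_{s'}\,ds\,ds'.
\]
On $[0,\beta]$ we have $\mathcal C(s)=\mathcal C(\beta-s)\ge0$, and $\int_0^\beta\mathcal C(s)ds=2\kappa$. Therefore
\[
S=\frac14\int_0^\beta\!\!\int_0^\beta\mathcal C(|s-s'|)\,|d_s-d_{s'}|^2ds\,ds'\ge0,
\]
and \eqref{dom} follows.

The potential $V$ is of Kato class, so $e^{-\beta\Hat}$ is bounded from $L^1$ to $L^\infty$ \cite{Si}. By \eqref{rankone} and \eqref{dom}, the projection onto the indicator function of a cube $b\subset\RR^{3N}$ has weight at most $|b|^{-1}\cdot C|b|^2=C|b|$. Now divide a fixed cube $b_0$ into dyadic subcubes of generation $l$. The projection onto the corresponding step functions has weight at most $C|b_0|$. As $l\to\infty$, these projections increase to multiplication by $\one_{b_0}$. By normality, $\varphi(\one_{b_0})\le C|b_0|$. This proves (1). \qed

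\end{document}
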